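# Orthogonal polynomials for the rapidly rotating Euler equations in an ellipsoid

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper shows that fast rotation keeps an ideal fluid in almost every ellipsoid smooth for an arbitrarily long time, however large its initial velocity. We expand the velocity in vector orthogonal polynomials that are divergence-free and tangent to the boundary. The Coriolis force preserves each degree, and a matrix weight shows that transport by a tangent field costs only one power of the degree. In every ellipsoid this gives estimates independent of the rotation rate, and convergence to a resonant system. We then use symmetry-adapted polynomials to prove that almost every ellipsoid has no resonant triads of inertial modes, so that the resonant system is linear. A 2-adic argument gives the same conclusion for axisymmetric flow with swirl in the ball.

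## 1. Introduction

Let $\mathbb B\subset\mathbb R^3$ be the open unit ball and $M$ an invertible matrix. An ideal fluid in the ellipsoid $E=M\mathbb B$, rotating about $e=(0,0,1)$, is governed in the rotating frame by

$$
\partial_tu+u\cdot\nabla u+\varepsilon^{-1}e\times u+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u\cdot\mathbf n|_{\partial E}=0, \tag{1}
$$

where $\varepsilon>0$ is the Rossby number. The linear part is the Coriolis operator $\mathcal Cu:=P(e\times u)$, where $P$ is the Leray projector. Its eigenfunctions, the *inertial modes*, were found for spheroids by Bryan [4]. Every ellipsoid has a complete system of polynomial modes [2, 11, 14], and $\mathcal C$ commutes with a Legendre-type operator [7].

This paper treats the nonlinear problem as $\varepsilon\to0$, for data that are neither small nor specially prepared. There are two basic questions. Does the solution stay smooth for a time independent of $\varepsilon$? Does its lifespan tend to infinity?

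In a periodic box the first question is easy, and Babin, Mahalov and Nicolaenko [1] answered the second for almost all aspect ratios. In $\mathbb R^3$ the lifespan grows because of dispersion [13]. With walls, the closest results concern cylinders parallel to the axis, see [15] and, with viscosity, [3]. The book [5] surveys the subject. For a closed container with a smooth wall, such as the spheres and spheroids that model planetary cores, we know of no earlier answer to either question.

The obstacle is the pressure. Because of it $\mathcal C$ is not skew-adjoint in the usual Sobolev spaces, and the classical energy method [18] gives a time of existence that shrinks with $\varepsilon$. Nor should uniform bounds be expected in an arbitrary container, where waves can focus on attractors, cf. [6].

We prove the following.

* In **every** ellipsoid, smooth solutions exist and are bounded on a time interval independent of $\varepsilon$. Once the fast oscillations are removed, they converge to the solution of a resonant system (Theorems 7 and 8).
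* In **almost every** ellipsoid, the lifespan tends to infinity as $\varepsilon\to0$. This includes every spheroid with a transcendental aspect ratio, rotating about its axis. The same holds for axisymmetric flow in the ball (Theorem 17).

The method comes from Olver's construction of bases for the de Rham complex on the disk [16]. There, fields that are normal or tangent to the boundary are written as a matrix weight times a polynomial. Integration by parts and orthogonality confine each operator to a small block, which is then computed from symmetry and leading coefficients. We apply these steps in three dimensions to the quadratic term of (1).

The paper is organised in the following way.

**Section 2** splits the velocity into layers of orthogonal polynomials and introduces the matrix weight.

**Section 3** proves a triangle rule for three layers and deduces an energy estimate.

**Section 4** gives uniform existence and the limit $\varepsilon\to0$.

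**Section 5** shows that the geostrophic part of the limit is constant in time.

**Section 6** derives the frequencies of a spheroid from leading coefficients.

**Section 7** rules out resonant triads.

**Section 8** contains the main result on the lifespan.

**Section 9** lists what remains open.

| Notation | Meaning |
|---|---|
| $\Pi_n$, $\mathcal V_n$ | Polynomials of degree at most $n$, and the orthogonal complement of $\Pi_{n-1}$ in $\Pi_n$, in $L^2(E)$ |
| $H$ | Divergence-free fields in $L^2(E)^3$ that are tangent to $\partial E$ |
| $H_n$, $W_n$ | $H\cap\Pi_n^3$ and $H\cap\mathcal V_n^3$ |
| $\mathsf T(y)$ | The matrix weight $I-yy^\top$, where $y=M^{-1}x$ |
| $\Vert u\Vert$, $\Vert u\Vert_s$, $[u]$ | The $L^2$ norm and the norms in (3) |
| $B(u,v)$, $\bar B(u,v)$ | $P(u\cdot\nabla v)$ and its resonant part |
| $Q$ | Orthogonal projection onto $\ker\mathcal C$ |

Constants $C$ depend only on $M$ and on the order of the norms involved.

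## 2. Vector orthogonal polynomials in an ellipsoid

### 2.1 Polynomial layers

The first lemma is known [2, 7, 11, 14], and we include its short proof.

**Lemma 1.** *There is an orthogonal decomposition $\Pi_n^3=H_n\oplus\nabla\Pi_{n+1}$.*

*Proof.* Fields in $H$ are orthogonal to gradients. Conversely, let $u\in\Pi_n^3$ be orthogonal to $\nabla\Pi_{n+1}$, so that

$$
\int_E q\operatorname{div}u=\int_{\partial E}q\,u\cdot\mathbf n\qquad\text{for all }q\in\Pi_{n+1}.
$$

The choice $q=(1-|y|^2)\operatorname{div}u$ gives $\operatorname{div}u=0$. The choice $q=u\cdot\nabla|y|^2$, which on $\partial E$ is a positive multiple of $u\cdot\mathbf n$, then gives $u\cdot\mathbf n=0$. ∎

**Corollary 2.** *We have $H=\bigoplus_{n\ge1}W_n$, and $e^{\theta\mathcal C}$ is an isometry of each $W_n$ for all $\theta\in\mathbb R$.*

*Proof.* The projector $P$ is self-adjoint and preserves every $\Pi_n^3$, so it preserves every $\mathcal V_n^3$. Polynomials are dense and no nonzero constant field is tangent, which gives the decomposition. Multiplication by a constant matrix also preserves $\mathcal V_n^3$. Hence $\mathcal C$, which is skew-adjoint on $H$, preserves $W_n$. ∎

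### 2.2 A matrix weight for tangent fields

In the variable $y$, consider

$$
\mathcal L:=-\operatorname{div}(\mathsf T\nabla)=-\Delta+(y\cdot\nabla)^2+3\,y\cdot\nabla .
$$

Since $\mathsf Ty=0$ on the sphere, $\mathcal L$ is symmetric on $C^\infty(\overline{\mathbb B})$. It preserves $\Pi_n$ and multiplies terms of top degree by $n(n+3)$. It therefore equals $n(n+3)$ on $\mathcal V_n$.

A general derivative costs two powers of the degree. The next lemma shows that a derivative along a tangent field costs only one.

**Lemma 3.** *Let $f\in\Pi_n$ and $u\in H_j$, with $n,j\ge1$. Then*

$$
\|f\|_\infty\le Cn^2\|f\|,\qquad \|\nabla f\|_\infty\le Cn^4\|f\|,\qquad \|u\cdot\nabla f\|\le Cj^4n\,\|u\|\,\|f\|. \tag{2}
$$

*Proof.* An affine change of variables reduces everything to $E=\mathbb B$.

Projection onto three coordinates sends the surface measure of $S^4$ to a multiple of Lebesgue measure on $\mathbb B$. The polynomials of degree at most $n$ on $S^4$ form a rotation-invariant space of dimension $O(n^4)$. Its reproducing kernel is therefore a constant of size $O(n^4)$ on the diagonal, which gives the first bound. The second follows from Kellogg's inequality $\|\nabla f\|_\infty\le n^2\|f\|_\infty$ on the ball [12].

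Since $u$ is tangent, $y\cdot u=(1-|y|^2)q$ for a polynomial $q$, and $|q|\le\|\nabla(y\cdot u)\|_\infty$ by the mean value theorem. Direct multiplication gives

$$
u=\mathsf Tz,\qquad z:=u+qy,\qquad \|z\|_\infty\le Cj^4\|u\|.
$$

As $0\le\mathsf T\le I$, we have $|u\cdot\nabla f|^2\le|z|^2\,\nabla f\cdot\mathsf T\nabla f$. Finally,

$$
\int_{\mathbb B}\nabla f\cdot\mathsf T\nabla f=\langle\mathcal Lf,f\rangle\le n(n+3)\|f\|^2 .\qquad ∎
$$

**Remark.** The factorisation $u=\mathsf Tz$ is the three-dimensional form of the description of tangent polynomials in [16].

### 2.3 Norms adapted to the layers

Write $u_n$ for the component of $u\in H$ in $W_n$. Set $\Lambda u:=\sum nu_n$ and

$$
\|u\|_s:=\|\Lambda^su\|,\qquad [u]:=\sum_{n\ge1}n^6\|u_n\|. \tag{3}
$$

Let $X^s:=\{u\in H:\|u\|_s<\infty\}$. The embedding $X^s\subset X^{s'}$ is compact for $s'<s$. By Lemma 3 and the Cauchy–Schwarz inequality,

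$$
\|u\|_{C^1}\le C[u]\le C\|u\|_s\qquad\text{for }s>13/2 .
$$

The bound $\|\mathcal L^ku\|\le C\|u\|_{H^{2k}}$ and interpolation show that $H\cap H^s(E)^3$ embeds in $X^s$. Conversely, Kellogg's inequality gives $\|u\|_{C^k}\le C\sum n^{2k+2}\|u_n\|$. Thus $\bigcap_sX^s$ is exactly the set of fields in $H$ that are smooth up to the boundary.

## 3. Interactions between three layers

Define the trilinear form

$$
\beta(u,v,w):=\int_E(u\cdot\nabla v)\cdot w .
$$

For $u\in H$, integration by parts gives $\beta(u,v,w)=-\beta(u,w,v)$. The degree plays the role that the length of the wave vector plays on a torus.

**Lemma 4.** *If $u\in W_j$, $v\in W_k$ and $w\in W_l$, then $\beta(u,v,w)=0$ unless each of $j,k,l$ is less than the sum of the other two.*

*Proof.* The field $u\cdot\nabla v$ has degree less than $j+k$, so it is orthogonal to $w$ when $l\ge j+k$. Antisymmetry covers the case $k\ge j+l$. If $j\ge k+l$, then $u$ is orthogonal to $\sum_iw^i\nabla v^i$, where $v^i,w^i$ are Cartesian components, because this field has degree less than $k+l$. ∎

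For polynomial fields in $H$, put

$$
\tau_s(u,v,w):=\frac12\sum_{j,k,l}\bigl(l^{2s}-k^{2s}\bigr)\beta(u_j,v_k,w_l).
$$

Antisymmetry gives $\langle B(u,u),\Lambda^{2s}u\rangle=\tau_s(u,u,u)$.

**Proposition 5.** *For $s\ge1$,*

$$
|\tau_s(u,v,w)|\le C\bigl([u]\,\|v\|_s\|w\|_s+[v]\,\|u\|_s\|w\|_s+[w]\,\|u\|_s\|v\|_s\bigr).
$$

*Proof.* The summand is unchanged when $(k,v)$ and $(l,w)$ are exchanged, so it suffices to bound the terms with $k\le l$.

First let $j\le k$. By Lemma 4 we may assume $0\le l-k<j$, so that $l\le2k$ and $l^{2s}-k^{2s}\le2s\,j\,l^{2s-1}$. By the third bound in (2), the summand is at most

$$
Cj^5\|u_j\|\cdot k^s\|v_k\|\cdot l^s\|w_l\|.
$$

For fixed $j$, the difference $l-k$ takes at most $j$ values. The Cauchy–Schwarz inequality bounds the total by $C[u]\,\|v\|_s\|w\|_s$.

Now let $j>k$. By Lemma 4 we may assume $|l-j|<k$, so that $l\le2j$ and $l^{2s}\le2^sj^sl^s$. By the second bound in (2), the summand is at most

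$$
Ck^4\|v_k\|\cdot j^s\|u_j\|\cdot l^s\|w_l\|.
$$

For fixed $k$, the difference $l-j$ takes fewer than $2k$ values. The total is at most $C[v]\,\|u\|_s\|w\|_s$. ∎

## 4. The limit of fast rotation

We remove the fast oscillations by the filtering method of Schochet [17] and Grenier [10]. With $U=e^{t\mathcal C/\varepsilon}u$, equation (1) becomes

$$
\partial_tU+B_{t/\varepsilon}(U,U)=0,\qquad B_\theta(u,v):=e^{\theta\mathcal C}B(e^{-\theta\mathcal C}u,e^{-\theta\mathcal C}v). \tag{4}
$$

A nonzero complex polynomial field $u$ in $H$ is a *mode with frequency* $\sigma\in\mathbb R$ if $i\sigma u+\mathcal Cu=0$. The conjugate field then has frequency $-\sigma$. By Corollary 2, every polynomial field in $H$ is a finite sum $u=\sum_\sigma u^\sigma$ of modes.

For polynomial $u$ and $v$, the function $\theta\mapsto B_\theta(u,v)$ is thus a trigonometric polynomial. Its mean is

$$
\bar B(u,v)=\sum_{\sigma_1,\sigma_2}B(u^{\sigma_1},v^{\sigma_2})^{\sigma_1+\sigma_2},
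$$

and the *resonant system* is

$$
\partial_tU+\bar B(U,U)=0. \tag{5}
$$

### 4.1 Existence on a uniform time interval

Let $\mathfrak B$ denote any $B_\theta$, or $\bar B$. The group $e^{\theta\mathcal C}$ preserves the norms (3), so Lemma 3 and Proposition 5 give

$$
\|\mathfrak B(u,v)\|\le C\|u\|\,[v],\qquad \langle\mathfrak B(u,v),v\rangle=0,\qquad |\langle\mathfrak B(u,u),\Lambda^{2s}u\rangle|\le C[u]\,\|u\|_s^2 \tag{6}
$$

for polynomial fields, with constants independent of $\theta$. The first bound extends $\mathfrak B$ by continuity.

From now on we fix $s>s'>13/2$. A *solution* is continuous with values in $X^{s'}$ and locally bounded in $X^s$.

**Lemma 6.** *For $u_0\in X^s$, each of (4) and (5) has a unique maximal solution with $U(0)=u_0$, defined on an interval $[0,T^*)$. There is $\kappa>0$, depending only on $M$ and $s$, such that $T^*>\kappa/\|u_0\|_s$ and $\|U(t)\|_s\le2\|u_0\|_s$ for $t\le\kappa/\|u_0\|_s$. Moreover,*

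$$
\|U(t)\|_s\le\|u_0\|_s\exp\Bigl(C\int_0^t[U]\Bigr), \tag{7}
$$

*and $\int_0^{T^*}[U]=\infty$ if $T^*<\infty$.*

*Proof.* Let $U^N$ solve the equation projected orthogonally onto $H_N$. The projection commutes with $\Lambda$, so (6) gives

$$
\frac{d}{dt}\|U^N\|_s^2\le C[U^N]\,\|U^N\|_s^2\le C\|U^N\|_s^3 .
$$

Hence $\|U^N\|_s\le2\|u_0\|_s$ on an interval of the stated length, and $\partial_tU^N$ is bounded in $H$ there. By the Arzelà–Ascoli theorem and interpolation, a subsequence converges uniformly in $X^{s'}$. The limit is a solution by the first bound in (6). It satisfies (7) by Gronwall's inequality and lower semicontinuity of the norm.

The difference $\delta$ of two solutions $U$ and $U'$ satisfies

$$
\frac{d}{dt}\|\delta\|^2=-2\langle\mathfrak B(\delta,U),\delta\rangle\le C[U]\,\|\delta\|^2, \tag{8}
$$

which gives uniqueness. The construction can be restarted at any time with the same constants. This yields the maximal solution, the bound (7) on all of $[0,T^*)$, and the last assertion. ∎

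Write $u^\varepsilon$ for the solution of (1) and $T_\varepsilon(u_0)$ for its lifespan. By (7), the lifespan does not depend on the choice of $s$. For smooth data it is therefore the lifespan of the classical smooth solution.

**Theorem 7.** *In every ellipsoid, for all $\varepsilon>0$ and $u_0\in X^s$,*

$$
T_\varepsilon(u_0)>\kappa/\|u_0\|_s,\qquad \|u^\varepsilon(t)\|_s\le2\|u_0\|_s\quad\text{for }0\le t\le\kappa/\|u_0\|_s .
$$

*If $u_0$ is smooth, every norm $\|u^\varepsilon(t)\|_{C^k(\overline E)}$ is bounded on this interval independently of $\varepsilon$.*

*Proof.* Apply Lemma 6 to (4), and recall that $e^{t\mathcal C/\varepsilon}$ preserves the norms (3). For smooth data, use (7) with larger exponents. ∎

### 4.2 Convergence to the resonant system

**Theorem 8.** *Let $E$ be any ellipsoid, and suppose that (5) has a solution $U$ on $[0,T]$ with $U(0)=u_0$. Let $\varepsilon_i\to0$, and let $u_0^i$ be bounded in $X^s$ and converge to $u_0$ in $X^{s'}$. Then $T_{\varepsilon_i}(u^i_0)>T$ for large $i$. The corresponding solutions $u^i$ of (1) are bounded in $L^\infty(0,T;X^s)$, and*

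$$
\sup_{0\le t\le T}\|u^i(t)-e^{-t\mathcal C/\varepsilon_i}U(t)\|_{s'}\to0 .
$$

*Proof.* Put $U^i=e^{t\mathcal C/\varepsilon_i}u^i$ and $K=1+\max_{[0,T]}[U]$. For large $i$ we have $[u_0^i]<K$. Let $T_i$ be the supremum of the times $t\le T$ such that $U^i$ exists and satisfies $[U^i]\le K$ on $[0,t]$.

By Lemma 6, $U^i$ exists beyond $T_i$. On $[0,T_i]$ it is bounded in $X^s$ and Lipschitz in $H$, uniformly in $i$. Replace it by the constant $U^i(T_i)$ on $[T_i,T]$. Every subsequence then has a further subsequence along which $T_i\to T_\infty$ and $U^i\to V$ in $C([0,T];X^{s'})$.

For $t<T_\infty$ we pass to the limit in

$$
U^i(t)=u_0^i-\int_0^tB_{t'/\varepsilon_i}(U^i,U^i)\,dt'.
$$

By (6) we may replace $U^i$ in the integral by $V$, with an error tending to zero. We may then replace $V$ by a step function with polynomial values, with an error that is arbitrarily small uniformly in $i$. For such a step function the integrand is piecewise a trigonometric polynomial in $t'/\varepsilon_i$, and the integral converges to that of its mean.

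Hence $V$ solves (5) on $[0,T_\infty]$, and $V=U$ there by uniqueness. It follows that $[U^i(T_i)]\to[U(T_\infty)]\le K-1$. But $T_i<T$ would force $[U^i(T_i)]=K$. Thus $T_i=T$ eventually. The subsequence was arbitrary, so the theorem follows. ∎

## 5. Geostrophic flows

Fields in $\ker\mathcal C$ are called *geostrophic*. Since $\operatorname{curl}(e\times v)=-\partial_3v$ for divergence-free $v$, a polynomial field $v\in H$ is geostrophic exactly when $\partial_3v=0$. Both lemmas of this section are classical in substance, and the second is due to Greenspan [9].

**Lemma 9.** *The space $W_n\cap\ker\mathcal C$ has dimension one for odd $n$ and zero for even $n$. If $v,v',v''$ are geostrophic polynomials, then $\beta(v,v',v'')=0$.*

*Proof.* Multiplying $M$ on the right by an orthogonal matrix, we may assume that $M^{-1}e$ is parallel to the $y_3$-axis. The field $\tilde v(y)=M^{-1}v(My)$ is then divergence-free, tangent to the sphere, and independent of $y_3$.

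Tangency at both ends of each vertical chord gives $\tilde v^3=0$ and $y_1\tilde v^1+y_2\tilde v^2=0$. Together with the divergence condition this gives

$$
\tilde v=f(y_1^2+y_2^2)\,(-y_2,y_1,0)
$$

for a polynomial $f$. All fields of this form are geostrophic, which gives the dimensions.

In the original variables, $v=fAx$, $v'=f'Ax$ and $v''=f''Ax$ for a fixed matrix $A$, where the scalar factors $f,f',f''$ are constant along the field $Ax$. Therefore

$$
\beta(v,v',v'')=\int_Eff'f''\,A^2x\cdot Ax=\frac12\int_E(ff'f''Ax)\cdot\nabla|Ax|^2=0,
$$

because $ff'f''Ax\in H$. ∎

**Lemma 10.** *If $w,w'$ are modes with frequencies $\sigma\ne0$ and $-\sigma$, and $v$ is a geostrophic polynomial, then $\beta(w,w',v)+\beta(w',w,v)=0$.*

*Proof.* Taking the curl of the mode equations gives $i\sigma\operatorname{curl}w=\partial_3w$ and $-i\sigma\operatorname{curl}w'=\partial_3w'$. Hence

$$
w\cdot\nabla w'+w'\cdot\nabla w=\nabla(w\cdot w')+\frac1{i\sigma}\partial_3(w\times w').
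$$

Integrate against $v$ and use $\partial_3v=0$. The result is

$$
\frac1{i\sigma}\int_{\partial E}(e\cdot\mathbf n)\,(w\times w')\cdot v .
$$

This vanishes because all three vectors lie in the complexified tangent plane. ∎

**Corollary 11.** *In every ellipsoid, $Q\bar B(u,u)=0$ for $u\in X^{s'}$. Hence $QU$ is constant in time for solutions of (5) and of its projections onto $H_N$.*

*Proof.* For polynomial $u$ and geostrophic polynomial $v$, the two lemmas give

$$
\langle\bar B(u,u),v\rangle=\sum_\sigma\beta(u^\sigma,u^{-\sigma},v)=0 .
$$

The general case follows by density. The projection $Q$ preserves each $W_n$, so it commutes with the projection onto $H_N$. ∎

## 6. Symmetry-adapted modes in a spheroid

Consider the spheroid

$$
E_\gamma:=\{r^2+x_3^2/\gamma<1\},\qquad r^2=x_1^2+x_2^2,\quad\gamma>0 .
$$

Rotations about $e$ commute with $\mathcal C$ and preserve each layer. Every frequency therefore belongs to a symmetry-adapted mode, that is, one whose cylindrical components are proportional to $e^{im\phi}$ for some $m\in\mathbb Z$. Complex conjugation replaces $(\sigma,m)$ by $(-\sigma,-m)$, so we take $m\ge0$.

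For $k\ge0$ and $0\le2j\le k$, define

$$
a_j:=\frac{(-1/4)^j\,k!}{j!\,(m+1)_j\,(k-2j)!},\qquad b_j:=\frac{(k-2j)(k+2m+1)}{2(j+m+1)}\,a_j,
$$

where $(m+1)_j$ is the rising factorial. Set

$$
h(\xi):=\sum_ja_j\xi^j,\qquad g(\xi):=\sum_jb_j\xi^j=kh(\xi)-2(1+\xi)h'(\xi).
$$

The last identity follows from the formula for $a_{j+1}/a_j$. For $k\ge1$, the degrees of $h$ and $g$ are $\lfloor k/2\rfloor$ and $\lfloor(k-1)/2\rfloor$.

The following form of Bryan's frequency equation [4] requires only the leading coefficients of the pressure.

**Lemma 12.** *If a symmetry-adapted mode with $m\ge0$ has frequency $\sigma\notin\{0,\pm1\}$, then for some $k\ge1$*

$$
m\gamma\sigma\,h(\xi)=(1-\sigma)\,g(\xi),\qquad \xi:=\frac{1-\sigma^2}{\gamma\sigma^2}. \tag{9}
$$

*Proof.* By Lemma 1 we have $i\sigma u+e\times u+\nabla p=0$ for a polynomial $p$. Choose $p$ with mean zero, so that it is proportional to $e^{im\phi}$. Let $\nabla_h$ be the horizontal gradient and $J$ the horizontal rotation by $\pi/2$. Solving for the velocity gives

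$$
(u^1,u^2)=-\frac{(i\sigma-J)\nabla_hp}{1-\sigma^2},\qquad u^3=\frac{i\,\partial_3p}{\sigma}.
$$

In particular $p$ is not constant. The divergence and boundary conditions become

$$
\sigma^2\Delta_hp=(1-\sigma^2)\partial_3^2p\quad\text{in }E_\gamma,\qquad 
\sigma r\partial_rp+mp-\sigma\xi\,x_3\partial_3p=0\quad\text{on }\partial E_\gamma .
$$

Let $p$ have exact degree $m+k$. Its leading homogeneous part satisfies the first equation, so it is a nonzero multiple of

$$
(x_1+ix_2)^m\sum_ja_j(-\gamma\xi r^2)^jx_3^{k-2j}.
$$

The polynomial in the boundary condition has degree at most $m+k$ and is divisible by $r^2+x_3^2/\gamma-1$. Its homogeneous part of degree $m+k$ therefore vanishes at the complex point $(i/\sqrt\gamma,0,1)$. This gives

$$
0=\sum_ja_j\xi^j\bigl[\sigma(m+2j)+m-\sigma\xi(k-2j)\bigr]=m(1+\sigma)h(\xi)-\sigma\xi g(\xi). \tag{10}
$$

Dividing by $(1+\sigma)/(\gamma\sigma)$ yields (9). If $k=0$, then $m\ge1$, $h=1$ and $g=0$, so (9) is impossible. ∎

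To clear denominators, put $\hat h:=(\gamma\sigma^2)^{\deg h}h(\xi)$ and $\hat g:=(\gamma\sigma^2)^{\deg g}g(\xi)$. Then (9) is equivalent to $F_{km}(\sigma,\gamma)=0$, where $F_{km}\in\mathbb Q[\sigma,\gamma]$ is

$$
F_{km}:=\begin{cases}\hat g,&m=0,\\ m\gamma\sigma\hat h-(1-\sigma)\hat g,&m\ge1,\ k\text{ odd},\\ m\hat h-\sigma(1-\sigma)\hat g,&m\ge1,\ k\text{ even}.\end{cases}
$$

The flat limit $\gamma=0$ separates the frequencies into two kinds.

**Lemma 13.** *Regard $\gamma$ as an indeterminate, and let $k\ge1$.*

1. *The degree of $F_{km}$ in $\sigma$ does not drop at $\gamma=0$.*
2. *If $m=0$ or $k$ is odd, every root of $F_{km}(\cdot,0)$ is $\pm1$.*
3. *If $m\ge1$ and $k$ is even, $F_{km}(\cdot,0)$ has exactly one root other than $\pm1$. This root is simple, rational, and lies in $(-1/5,0)$. Moreover, $F_{km}$ has no root in $\mathbb Q(\gamma)\setminus\{0,\pm1\}$.*

*Proof.* The degree in $\sigma$ is at most $2\deg g$ when $m=0$, and at most $k$ otherwise. In the first two cases of the definition, $F_{km}(\sigma,0)$ is a nonzero multiple of $(1-\sigma^2)^{\deg g}$ and of $(1-\sigma)(1-\sigma^2)^{\deg g}$, respectively.

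In the third case write $k=2q$. The definitions give $b_{q-1}=-k(k+2m+1)a_q$, so

$$
F_{km}(\sigma,0)=a_q(1-\sigma)(1-\sigma^2)^{q-1}\bigl[m+\bigl(m+k(k+2m+1)\bigr)\sigma\bigr].
$$

Since $m+k(k+2m+1)\ge5m+6$, this proves everything except the last assertion.

Suppose that $\sigma\in\mathbb Q(\gamma)\setminus\{0,\pm1\}$ is a root, and let $\gamma\to\infty$.

If $\sigma$ does not tend to zero, then $\sigma^{-1}$ is bounded and $\xi\to0$. In the equation $m\gamma h(\xi)=(\sigma^{-1}-1)g(\xi)$, the left side is then unbounded and the right side is bounded, which is impossible.

If $\sigma\to0$, then $\sigma=O(1/\gamma)$ because it is a rational function, and so $\xi\to\infty$. By (10),

$$
\frac{m(1+\sigma)}{\sigma}=\frac{\xi g(\xi)}{h(\xi)}\to\frac{b_{q-1}}{a_q},
$$

which contradicts $\sigma\to0$. ∎

## 7. Absence of resonant triads

**Definition.** A *resonant triad* consists of three nonzero frequencies, not necessarily distinct, whose sum is zero. An ellipsoid is *non-resonant* if it has no resonant triad.

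### 7.1 Spheroids

**Theorem 14.** *If $\gamma$ is transcendental, then $E_\gamma$ is non-resonant.*

*Proof.* The field $\mathbb Q(\gamma)\subset\mathbb C$ is a field of rational functions, so it carries the valuation given by the order of vanishing at $\gamma=0$. Extend this valuation to the algebraic closure $\mathbb K\subset\mathbb C$ of $\mathbb Q(\gamma)$.

By part 1 of Lemma 13, the roots of $F_{km}$ in $\mathbb K$ are integral for the valuation. Their residues, counted with multiplicity, are the roots of $F_{km}(\cdot,0)$. By Lemma 12, each nonzero frequency is $\pm1$ or, up to sign, a root of some $F_{km}$. Hence it and all its conjugates over $\mathbb Q(\gamma)$ have residues in

$$
S:=\{\pm1\}\cup\{z\in\mathbb Q:0<|z|<1/5\}.
$$

We claim that every nonzero frequency has a conjugate with residue $\pm1$. This is clear except in case 3 of Lemma 13. In that case a root other than $0,\pm1$ lies outside $\mathbb Q(\gamma)$, so it has at least two distinct conjugates. At most one of them has a residue different from $\pm1$, which proves the claim.

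Suppose that $\sigma_1+\sigma_2+\sigma_3=0$ is a resonant triad. Apply an automorphism of $\mathbb K$ over $\mathbb Q(\gamma)$ that sends $\sigma_1$ to a conjugate with residue $\pm1$. Taking residues gives

$$
\pm1+z_2+z_3=0,\qquad z_2,z_3\in S .
$$

If both $z_2$ and $z_3$ are $\pm1$, the left side is odd. If exactly one of them is, the left side is not an integer. If neither is, then $|z_2+z_3|<2/5$. Each case is a contradiction. ∎

### 7.2 General ellipsoids

**Theorem 15.** *The ellipsoid $M\mathbb B$ is non-resonant for every $M\in GL_3(\mathbb R)$ outside a countable union of proper algebraic subsets. In particular this holds for almost every $M$.*

*Proof.* The map $\varphi\mapsto M\varphi(M^{-1}\cdot)$ takes the layer $W_n$ of the ball onto that of $M\mathbb B$. Fix a real basis $(\varphi_\alpha)$ of the layer of the ball. The frequencies in degree $n$ are the roots of

$$
\det\Bigl(\int_{\mathbb B}M\varphi_\alpha\cdot\bigl(i\sigma M\varphi_{\alpha'}+e\times M\varphi_{\alpha'}\bigr)\Bigr)_{\alpha,\alpha'} .
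$$

This is a polynomial in $\sigma$ and in the entries of $M$. Its leading coefficient in $\sigma$ is a nonzero constant times a Gram determinant, so it never vanishes.

By Lemma 9 and the skew-adjointness of $\mathcal C$, the multiplicity of the root $\sigma=0$ does not depend on $M$. Dividing by that power of $\sigma$ and by the leading coefficient gives a monic polynomial $\chi_n(\sigma;M)$. Its roots are the nonzero frequencies in degree $n$, and its coefficients are rational functions of $M$ without poles on $GL_3(\mathbb R)$.

For each $n_1,n_2,n_3$, form the product of $\sigma_1+\sigma_2+\sigma_3$ over all choices of a root $\sigma_i$ of $\chi_{n_i}$. It is symmetric in each set of roots, so it is a rational function of $M$ without poles. By Theorem 14 it is nonzero at $M=\operatorname{diag}(1,1,\sqrt\gamma)$ for transcendental $\gamma$. Its zero set is therefore a proper algebraic subset, and every resonant $M$ lies in one of these countably many sets. ∎

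**Remark.** Restricting the proof to diagonal $M$ shows that almost every ellipsoid rotating about a principal axis is also non-resonant.

### 7.3 Axisymmetric modes in the ball

Theorem 14 does not apply to the ball, where $\gamma=1$. For $m=0$ we can replace the valuation at $\gamma=0$ by the 2-adic valuation. The 2-adic behaviour of Legendre polynomials has long been used to study their irreducibility [19].

**Proposition 16.** *In the ball, no three nonzero frequencies of axisymmetric modes sum to zero.*

*Proof.* Let $m=0$ and $\gamma=1$. The polynomial $\sum_ja_jr^{2j}x_3^{k-2j}$ is harmonic and equals $1$ at the north pole. Hence $\sigma^kh(\xi)$ is the Legendre polynomial $P_k(\sigma)$, and differentiation gives $\sigma^{k-1}g(\xi)=P_k'(\sigma)$. By Lemma 12, every nonzero axisymmetric frequency is $\pm1$ or a root of some $P_k'$.

The monic multiples $\pi_j$ of $P_{j+1}'$ are ultraspherical polynomials with parameter $3/2$. They satisfy [8, §18.9]

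$$
\pi_0=1,\qquad\pi_1=\sigma,\qquad\pi_{j+1}=\sigma\pi_j-\frac{j(j+2)}{(2j+1)(2j+3)}\,\pi_{j-1}.
$$

The coefficient in the recurrence is a 2-adic integer congruent to $j$ modulo $2$. By induction,

$$
\pi_{2q}\equiv(\sigma+1)^{2q},\qquad\pi_{2q+1}/\sigma\equiv(\sigma+1)^{2q}\pmod 2,
$$

where $\pi_{2q+1}/\sigma$ is a polynomial because $\pi_{2q+1}$ is odd.

Fix an extension of the 2-adic valuation to $\overline{\mathbb Q}$. Every nonzero frequency is then integral with residue $1$. A sum of three of them also has residue $1$, so it is not zero. ∎

## 8. Long-time existence

We can now combine the uniform estimates with the absence of triads. A field is *axisymmetric* if it is equivariant under rotations about $e$. Swirl is allowed.

**Theorem 17.** *Let $s>s'>13/2$, and suppose that one of the following holds.*

* *(a) $E$ is non-resonant. This is the case for almost every $M$, and for $E=E_\gamma$ with $\gamma$ transcendental.*
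* *(b) $E$ is the ball, and only axisymmetric data are considered.*

*Then for all $R,T>0$ there is $\varepsilon_0>0$ such that*

$$
T_\varepsilon(u_0)>T\qquad\text{whenever }\|u_0\|_s\le R\text{ and }0<\varepsilon\le\varepsilon_0 .
$$

*Moreover, uniformly over these data,*

$$
\sup_{0\le t\le T}\bigl\|u^\varepsilon(t)-v-e^{-t\mathcal C/\varepsilon}w(t)\bigr\|_{s'}\to0\qquad\text{as }\varepsilon\to0 .
$$

*Here $v=Qu_0$ is independent of time, and $w$ is the global solution of the linear equation*

$$
\partial_tw+\bar B(v,w)+\bar B(w,v)=0,\qquad w(0)=u_0-v. \tag{11}
$$

*In particular, $T_\varepsilon(u_0)\to\infty$ for every smooth $u_0\in H$ in case (a), and for every smooth axisymmetric $u_0\in H$ in case (b).*

*Proof.* We first show that the resonant system has a global solution. Let $U^N$ solve (5) projected onto $H_N$. By Corollary 11, $U^N=v^N+w^N$, where $v^N$ is the projection of $v$ onto $H_N$ and $Qw^N=0$.

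In case (b), all the operators involved commute with rotations about $e$, so $U^N$ stays axisymmetric. In both cases, therefore, no three frequencies present in $w^N$ sum to zero.

The fields $v^N$ and $w^N$ are orthogonal in $X^s$. Hence $\frac{d}{dt}\|w^N\|_s^2$ equals $-2$ times the mean over $\theta$ of

$$
\tau_s(Z_\theta,Z_\theta,Z_\theta),\qquad Z_\theta:=v^N+e^{-\theta\mathcal C}w^N .
$$

Expand this by trilinearity.

* The term with no factor $w^N$ vanishes by Lemma 9, since each layer of $v^N$ is geostrophic.
* The terms with one factor $w^N$ have mean zero, since $w^N$ has no zero frequency.
* The term with three factors $w^N$ has mean zero, since there is no resonant triad.
* The terms with two factors $w^N$ are at most $C\|v\|_s\|w^N\|_s^2$, by Proposition 5.

It follows that, for all $t\ge0$ and all $N$,

$$
\|w^N(t)\|_s\le\|u_0\|_s\,e^{C\|u_0\|_st}. \tag{12}
$$

Passing to the limit as in Lemma 6 gives a global solution $U=v+w$ of (5), and $w$ obeys (12).

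The term $\bar B(v,v)$ and the geostrophic part of $\bar B(w,w)$ vanish by Corollary 11. The remaining part of $\bar B(w,w)$ vanishes because there are no triads. Thus $w$ solves (11).

Now take any $\varepsilon_i\to0$ and any admissible data with $\|u_0^i\|_s\le R$. A subsequence of the data converges in $X^{s'}$ to an admissible $u_0$ with $\|u_0\|_s\le R$. Theorem 8 applies on $[0,T]$, because the resonant solution $U$ starting from $u_0$ is global. By (8), (12) and interpolation, the resonant solutions starting from $u_0^i$ also converge to $U$ in $C([0,T];X^{s'})$.

Thus no sequence of Rossby numbers and data can violate either conclusion, and the theorem follows. ∎

**Remark.** The theorem covers all data in $H\cap H^7(E)^3$ that satisfy the symmetry required in case (b). No boundary compatibility beyond tangency is needed.

**Remark.** In any ellipsoid, resonant or not, a geostrophic field is a stationary solution of (5). Theorem 8 therefore gives $T_\varepsilon\to\infty$ for data that are bounded in $X^s$ and approach a geostrophic field in $X^{s'}$, at any rate.

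## 9. Future directions

We have shown that the Euler equations in any ellipsoid have estimates uniform in the rotation rate, and that in almost every ellipsoid the lifespan tends to infinity.

The lifespan question for non-axisymmetric flow in the exact ball is not settled here. Theorems 7 and 8 apply to such flow, and Theorem 17 would follow if the ball were non-resonant. That is an arithmetic question about the roots of $F_{km}(\cdot,1)$, which Proposition 16 answers only for $m=0$.

Our proof gives no rate for $\varepsilon_0$. A rate would require lower bounds for the sums $\sigma_1+\sigma_2+\sigma_3$, which may be accessible through transcendence measures for $\gamma$.

Section 3 makes no use of the Coriolis term. It should therefore apply to other large terms that preserve the layers, such as buoyancy in a linearly stratified fluid. Viscosity with a no-slip wall is of a different nature, since the Stokes operator does not preserve the layers and Ekman boundary layers appear.
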